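# Constant mean curvature surfaces of genus one and two bounded by a circle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Which topological types of compact constant mean curvature (cmc) surfaces in $\mathbb R^3$ can span a round circle? Besides the planar disc and the spherical caps there are Kapouleas' examples, of genus at least three. We construct examples of genus one and of genus two for every sufficiently small non-zero mean curvature. Since a cmc disc spanning a circle is umbilical, it follows that a circle is spanned by a non-umbilical cmc surface of genus $g$ if and only if $g\ge1$. The main tool is a blow-up of the spectral curves of Wente tori, which shows that some of these tori have no Jacobi fields except those induced by rigid motions.

## 1. Introduction

A compact, connected, oriented surface, smoothly immersed up to its boundary, *spans* a circle if its boundary is mapped diffeomorphically onto that circle. The cmc surfaces spanning a circle have been studied for decades as the analogues with boundary of closed cmc surfaces; see the survey [11]. The umbilical examples are the planar disc and the spherical caps. Rigidity is known under additional hypotheses, for instance for stable discs [2], for discs of small area [12], and for embedded surfaces transverse to the plane of the circle [4]. On the other hand, Kapouleas [8] found non-umbilical examples of every genus $g\ge3$. As far as we know, no example of genus one or two has been found since.

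We settle both of these cases. Our main result (Theorem 5.3) states that, for every sufficiently small $H>0$, the unit circle is spanned by a surface of genus one and by a surface of genus two with constant mean curvature $H$.

The remaining genus is zero, where it is a classical conjecture that only the umbilical examples occur. Proposition 2.1 proves this. Its short proof may have been found independently in recent work, and we claim no priority for it. Together with [8], these results determine exactly which genera occur. We do not address the conjecture that embedded examples are umbilical.

Our starting point is the idea of Carberry, Klein and Schmidt [6] to rescale the spectral parameter of a sequence of cmc tori at the rate of the smallest branch point. The geometric blow-up is then a minimal surface, and the spectral curves converge to a curve of Korteweg–de Vries (KdV) type. We apply this rescaling to the Wente tori [17, 1, 3, 5]. In the limit one can read off that the monodromies are simultaneously trivial only at the Sym point. From this we deduce that the tori are nondegenerate.

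Nondegeneracy lets us cut a small, exactly round hole into a torus, which gives genus one. For genus two we join two tori and a sphere through a branched plane containing the circle. Its two branch points open up into tiny Enneper surfaces.

Several ideas come from earlier work. Joining Wente tori by way of a sphere goes back to Kapouleas [9]. The proof of nondegeneracy uses the Whitham identity, as in [10, 5], and the recursion of Pinkall and Sterling [15]. The weighted estimates follow the gluing method of Mazzeo, Pacard and Pollack [13], and the last obstruction is removed variationally, as in [14].

In Section 2 we recall the integrable system and treat discs. Section 3 contains the blow-up of the spectral data and the nondegeneracy of the tori. In Section 4 we solve a linear problem on the branched plane, and in Section 5 we prove the main result.

## 2. The integrable system and the boundary circle

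**The connection form.** We identify $\mathbb R^3$ with $\mathfrak{su}(2)$ so that $[X,Y]=X\times Y$. Then $\mathrm{SU}(2)$ is a round sphere of radius $2$.

Let $f$ be an immersion of an oriented surface, with unit normal $N$, mean curvature $H_f$ and Hodge star $*$. Since $d{*}df=H_f[df\wedge df]$, the form $\alpha=a\,df+b\,{*}df$ has curvature
$$d\alpha+\tfrac12[\alpha\wedge\alpha]=\tfrac12(a^2+b^2+2bH_f)\,[df\wedge df].\tag{2.1}$$
For a constant $H\ne0$ we parameterise the conic $a^2+b^2+2bH=0$ by $\lambda\in\mathbb C^\times$, so that
$$\alpha_\lambda=iH(1-\lambda^{-1})\,\partial f-iH(1-\lambda)\,\bar\partial f .\tag{2.2}$$
These connections are flat precisely when $H_f=H$.

**Discs.** For a disc, a single member of this family suffices.

**Proposition 2.1.** *A cmc disc that spans a circle is a planar disc or a spherical cap.*

*Proof.* For $H=0$ this follows from the maximum principle. Let $H\neq0$. Write the positively oriented boundary as $f(s)=(\cos s,\sin s,0)$, and let $\nu={*}df(\partial_s)$ be the outer conormal. Stokes' theorem gives the flux formula
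$$\oint\nu\,ds=H\oint f\times df=2\pi He_3 .$$

By (2.1) there is a map $F$ from the disc to $\mathrm{SU}(2)$ with $F^{-1}dF=-2H{*}df$. Put $R(s)=\exp(se_3)$ and $G(s)=F(s)R(s)$. Then $G(2\pi)=-G(0)$ and $G^{-1}G'=R^{-1}(e_3-2H\nu)R$. Hence
$$\int_0^{2\pi}|G'|^2ds=2\pi(1+4H^2)-4H\oint\langle\nu,e_3\rangle\,ds=2\pi .$$
Antipodal points of $\mathrm{SU}(2)$ have distance $2\pi$. By the Cauchy–Schwarz inequality, $G$ is a geodesic of constant speed, so $R^{-1}\nu R$ is constant.

The flux formula now gives $\nu=\nu_0f+He_3$ with constant $\nu_0$. Thus $N=\nu_0e_3-Hf$ and $N'=-Hf'$ along the boundary, so every boundary point is umbilical. The holomorphic Hopf differential therefore vanishes, and $f$ immerses the disc into a round sphere. Attaching the cap on the other side of the circle gives a covering of that sphere, which must be one-sheeted. ∎

The last argument also shows that a surface of positive genus spanning a circle is never totally umbilical.

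**Symes' method.** A *potential* is a Laurent polynomial $\zeta=\sum_{k=-1}^2\zeta_k\lambda^k$ with values in $\mathfrak{sl}(2,\mathbb C)$ such that
$$\zeta_{1-k}=-\zeta_k^*,\qquad \zeta_{-1}\in\begin{pmatrix}0&\mathbb R_+\\0&0\end{pmatrix},\qquad \operatorname{tr}(\zeta_{-1}\zeta_0)\ne0 .$$
We use the following form of Symes' method; see [7, Section 3] and [6, Section 2].

There is a unique factorisation $\exp(z\zeta)=\hat FB$, smooth in $z\in\mathbb C$, with the following properties. The factor $\hat F$ is holomorphic in $\lambda\in\mathbb C^\times$ and unitary for $|\lambda|=1$. The factor $B$ is holomorphic for $|\lambda|\le1$, and at $\lambda=0$ it is upper triangular with positive diagonal.

Put $F_\lambda=\hat F_\lambda\hat F_1^{-1}$. Then
$$f=-\tfrac iH\,\partial_\lambda F_\lambda\big|_{\lambda=1}\tag{2.3}$$
is a conformal immersion with mean curvature $H$, and $F_\lambda^{-1}dF_\lambda=\alpha_\lambda$. The polynomial Killing field $\xi=F^{-1}\zeta F$ satisfies $d\xi+[\alpha_\lambda,\xi]=0$ and has the form
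$$\xi=-iHf_z\lambda^{-1}+\xi_0+\xi_1\lambda+iHf_{\bar z}\lambda^2 .\tag{2.4}$$

## 3. Blowing up the spectral curves of Wente tori

**Spectral data.** Choose $\vartheta\in(\frac\pi2,\pi)$ with
$$\int_0^\vartheta\frac{\cos\phi\;d\phi}{\sqrt{\cos\phi-\cos\vartheta}}=0 .\tag{3.1}$$
This is possible because the integral is positive for $\vartheta=\frac\pi2$ and tends to $-\infty$ as $\vartheta\to\pi$. Put $t_\pm=e^{\pm i\vartheta}$ and $D(t)=(t-t_+)(t-t_-)$. For small $\ell>0$ we use the blown-up spectral parameter
$$t=-\ell\,(\lambda-1)^2/\lambda .$$
Under the rescaling $\lambda=\ell\tilde\lambda$ of [6], it tends to $-1/\tilde\lambda$. The unit circle becomes the shrinking interval $[0,4\ell]$.

Consider the elliptic differentials
$$dp_1=\frac{iC_1(t-t_0)\,dt}{\sqrt{(4\ell-t)D(t)}},\qquad dp_2=\frac{iC_2\,t\,dt}{\sqrt{tD(t)}} .$$
For $\ell=0$ both live on the same elliptic curve, the limiting KdV spectral curve.

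We have $D(e^{i\phi})=2e^{i\phi}(\cos\phi-\cos\vartheta)$. So (3.1) says that $dp_2$ integrates to zero along the arc of $|t|=1$ that joins $t_-$ to $t_+$ through $1$. We define $t_0$ by requiring the same of $dp_1$ along the complementary arc. Then $t_0$ is real and continuous in $\ell\ge0$. For $\ell=0$ it is a weighted mean of $\cos\phi$ over $[\vartheta,\pi]$. Hence $t_0<0$ for small $\ell$.

Let $p_j$ be the integral of $dp_j$ from the real branch point, which is $4\ell$ for $j=1$ and $0$ for $j=2$. Compute $p_j(t_\pm)$ through the upper and the lower half-plane, respectively. The conditions just imposed give $p_j(t_+)=p_j(t_-)$, and by symmetry this value is imaginary. Twice this value generates the periods. It is non-zero, because a differential with a single double pole on an elliptic curve is not exact. We choose $C_j>0$ so that $p_j(t_+)=\pm\pi i$. Then $e^{p_j}$ is single-valued on its elliptic curve.

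**Lemma 3.1.** *Let $\ell>0$ be sufficiently small.*

1. *The number $\theta(\ell)=\frac1\pi\big|\int_0^{4\ell}dp_1\big|$ is positive and continuous in $\ell$, and it tends to $0$ with $\ell$.*
2. *If $\operatorname{Re}p_1=0$ and $e^{2p_2}=1$ at some $t\in\mathbb C$, then $t\in\{0,t_+,t_-\}$.*

*Proof.* Statement (1) follows from $t_0<0$.

For (2), let $Z\subset\mathbb C$ be the zero set of the well-defined function $|\operatorname{Re}p_2|$. The local behaviour of $p_2$ shows that $Z$ is a graph with exactly one unbounded end. It has a vertex of degree three at $0$, vertices of degree one at $t_\pm$, and no other vertices. By the maximum principle it has no cycle, and it contains $[0,\infty)$.

Hence $Z$ consists of this ray and two conjugate arcs from $0$ to $t_\pm$. These arcs do not return to the real axis, since they would then form a cycle. Along each of them $p_2$ runs monotonically from $0$ to $\pm\pi i$, so $e^{2p_2}\neq1$ in its interior.

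At a point $t>0$, the equation $e^{2p_2}=1$ forces $t\ge t_*$, where $t_*>0$ does not depend on $\ell$. For $t>4\ell$ the form $dp_1$ is real and has no zero, so $\operatorname{Re}p_1\ne0$ there. It suffices to take $4\ell<t_*$. ∎

**The tori.** Fix a small $\ell$ with $\theta(\ell)=1/n$ for an integer $n$, and replace $p_1$ by $np_1$. Let $\beta+\beta^{-1}=2-t_+/\ell$, and put
$$v(\lambda)=\frac{(\lambda-\beta)(\lambda-\bar\beta)}{|\beta|},\qquad \zeta=\begin{pmatrix}0&\lambda^{-1}v(\lambda)\\-\lambda^2v(\lambda^{-1})&0\end{pmatrix}.$$
This is a potential without zeros. It is one of the off-diagonal potentials singled out in [6].

Its eigenvalue $\eta$ satisfies $\eta^2=-\lambda D(t)/\ell^2$, with four distinct roots in $\mathbb C^\times$. Since
$$tD=\ell^3(\lambda-1)^2\eta^2/\lambda^2,\qquad (4\ell-t)D=-\ell^3(\lambda+1)^2\eta^2/\lambda^2,$$
both differentials lift to the curve of $\eta$. There $dp_j=b_j\,d\lambda/(2\lambda^2\eta)$, where, up to non-zero constant factors,
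$$b_1=(\lambda-1)\big(\ell(\lambda-1)^2+t_0\lambda\big),\qquad b_2=(\lambda-1)^2(\lambda+1).\tag{3.2}$$

**Proposition 3.2.** *The immersion (2.3) has periods $\gamma_1\in\mathbb R^\times$ and $\gamma_2\in i\mathbb R^\times$, and it satisfies $f(\bar z)=f(z)^t$. Moreover*
$$F_\lambda(z+\gamma_j)=\pm M_j(\lambda)F_\lambda(z),\qquad M_j=\cosh p_j+\eta^{-1}\sinh p_j\;\zeta .$$
*For $\lambda\neq1$, the common centraliser of $M_1$ and $M_2$ in $\mathfrak{sl}(2,\mathbb C)$ is $\mathbb C\zeta(\lambda)$.*

*Proof.* The matrix $M_j$ is holomorphic on $\mathbb C^\times$. It is unitary for $|\lambda|=1$, where $p_j$ is imaginary and $\zeta/\eta$ is Hermitian.

As $\lambda\to0$ we have $t/\eta^2\to\ell$. Hence $e^{p_j}=\pm\exp(\gamma_j\eta+O(\lambda^{1/2}))$, with an exponent that is odd in $\eta$, with $\gamma_1$ real and with $\gamma_2$ imaginary. So $\exp(\gamma_j\zeta)M_j^{-1}$ extends holomorphically to $\lambda=0$, where it is unipotent and upper triangular up to sign. Uniqueness of the factorisation gives $\hat F(z+\gamma_j)=\pm M_j\hat F(z)$.

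By the choice of $\ell$ and by (3.2), we have $M_j(1)=\pm\mathbb 1$ and $M_j'(1)=0$. Thus $f$ is periodic. The symmetry holds because $\zeta$ has real coefficients.

If $t\notin\{0,t_\pm\}$, then one of the $M_j$ has distinct eigenvalues by Lemma 3.1. If $t=t_\pm$, then $\eta^{-1}\sinh p_2\ne0$ because $b_2\ne0$. In both cases some $M_j$ is a non-central linear combination of $\mathbb 1$ and $\zeta$. ∎

Let $T=\mathbb C/(\gamma_1\mathbb Z+\gamma_2\mathbb Z)$. The torus $f:T\to\mathbb R^3$ is symmetric under a reflection that fixes the closed curve $\mathbb R/\gamma_1\mathbb Z$. Like every cmc torus, it has no umbilical points.

**Jacobi fields.** Let $J=\Delta+|dN|^2$ be the Jacobi operator of $f$.

**Proposition 3.3.** *Every real solution $u$ of $Ju=0$ on $T$ is the normal component of a Killing field of $\mathbb R^3$.*

*Proof.* Form the connection (2.2) for the immersions $f+\epsilon uN$, each with its own conformal structure. Let $\dot\alpha$ be the derivative at $\epsilon=0$. It is a Laurent polynomial with degrees between $-1$ and $1$, and
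$$\dot\alpha=iH(\lambda-1)\,d(uN)+O((\lambda-1)^2).\tag{3.3}$$
By (2.1), $A=\dot\alpha$ satisfies $dA+[\alpha\wedge A]=0$. So does $A=\lambda\partial_\lambda\alpha$. For either form, the periods $I_j=\int_0^{\gamma_j}FAF^{-1}$ obey
$$(\operatorname{Ad}M_1-1)I_2=(\operatorname{Ad}M_2-1)I_1 .\tag{3.4}$$
For $A=\lambda\partial_\lambda\alpha$ we have $I_j=\lambda M_j'M_j^{-1}$, and so $\lambda\operatorname{tr}(I_j\zeta)=b_j$. For $A=\dot\alpha$ we put
$$c_j=\lambda\operatorname{tr}(I_j\zeta)=\lambda\int_0^{\gamma_j}\operatorname{tr}(\dot\alpha\,\xi).$$

*Step 1: $c_1=c_2=0$.* The coefficients of $\lambda^{\mp1}$ in $\alpha$ take null values for every $\epsilon$. Their derivatives are therefore orthogonal to $f_z$ and to $f_{\bar z}$, respectively. By (2.4), $c_j$ is a polynomial of degree at most three. By (3.3) we have $I_j=O((\lambda-1)^2)$, so $(\lambda-1)^2$ divides $c_j$.

At each of the four roots of $\eta^2$ we have $M_j=\pm(\mathbb 1+n_j\zeta)$ with $n_2\ne0$. There $(\operatorname{ad}\zeta)^2=-2\operatorname{tr}(\zeta\,\cdot)\,\zeta$ and $(\operatorname{ad}\zeta)^3=0$. Applying $\operatorname{ad}\zeta$ to (3.4) gives $n_1c_2=n_2c_1$ and $n_1b_2=n_2b_1$.

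So $c_1b_2-c_2b_1$ vanishes at these four roots and to third order at $1$. Its degree is at most six, so it is zero. The quadratic factor of $b_1$ in (3.2) is coprime to $b_2$, hence it divides $c_1$. Since $(\lambda-1)^2$ also divides $c_1$, we get $c_1=0$, and then $c_2=0$.

*Step 2: a rational primitive.* From now on $A=\dot\alpha$. By Step 1, $I_j\in\zeta^\perp$. For generic $\lambda$, (3.4) yields a unique $Y\in\zeta^\perp$ with $(\operatorname{Ad}M_j-1)Y=I_j$ for both $j$. Then
$$\chi=F^{-1}\Big(Y+\int_0^zF\dot\alpha F^{-1}\Big)F$$
is defined on $T$, is meromorphic in $\lambda\in\mathbb C^\times$, and satisfies
$$d\chi+[\alpha,\chi]=\dot\alpha .\tag{3.5}$$
By Lemma 3.1, poles can occur only at $\lambda=1$ and at the roots of $\eta^2$. There is none at $\lambda=1$, because $e^{\pm2p_1}-1$ vanishes there to exactly second order and $I_1=O((\lambda-1)^2)$.

We claim that $\chi$ grows at most polynomially as $\lambda\to0$. The component $\operatorname{tr}(\chi\xi)=\int_0^z\operatorname{tr}(\dot\alpha\xi)$ is a Laurent polynomial. For the other components write $F=\exp(z\zeta)\tilde B^{-1}$, where $\tilde B=\hat F_1B$ is bounded near $\lambda=0$. Let $\chi_\pm$ and $A_\pm$ be the components of $\tilde B^{-1}\chi\tilde B$ and $\tilde B^{-1}\dot\alpha\tilde B$ in the $\pm2\eta$-eigenspaces of $\operatorname{ad}\zeta$. Then
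$$(e^{\pm2p_j}-1)\,\chi_\pm(z)=\int_z^{z+\gamma_j}e^{\pm2(z'-z)\eta}A_\pm(z').$$
The forms $A_\pm$ grow polynomially, and $|e^{p_j}|$ is comparable to $|e^{\gamma_j\eta}|$. For each small $\lambda$, choose $j$ with $|\operatorname{Re}(\gamma_j\eta)|\ge|\gamma_j\eta|/2$. The claim follows. The same holds as $\lambda\to\infty$, because $\chi_{1/\bar\lambda}=-\chi_\lambda^*$. Thus $\chi$ is rational in $\lambda$.

*Step 3: reducing the degree.* At a pole $\lambda_0\in\mathbb C^\times$, the leading coefficient of $Y$ commutes with $M_1$ and $M_2$. By Proposition 3.2 it is a multiple of $\zeta(\lambda_0)$. Subtracting rational multiples of $\xi$ preserves (3.5), so we can successively remove these poles. Then $\chi$ is a Laurent polynomial.

Let $\chi_k\lambda^k$ be its lowest term. If $k\le-1$, the coefficient of $\lambda^{k-1}$ in (3.5) shows that $\chi_k=\phi f_z$ for some function $\phi$. If $k\le-2$, the $d\bar z$-part of the coefficient of $\lambda^k$ shows that $\phi$ is holomorphic, hence constant. We then remove the term by subtracting a multiple of $\lambda^{k+1}\xi$. Highest terms of degree $k\ge2$ are removed in the same way, using $\lambda^{k-2}\xi$.

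We arrive at $\chi=\alpha_\lambda(X)+\chi_0$, where $X$ is a complex vector field on $T$ and $\chi_0$ does not depend on $\lambda$. At $\lambda=1$, (3.5) says that $\chi_0$ is constant. Its $\lambda$-derivative there reads $d\big(Xf+[f,\chi_0]\big)=d(uN)$. We integrate this equation and take the real part of its normal component. ∎

## 4. A linear problem on a branched plane

We say that a harmonic function near $w=\infty$ has an *end of type* $q\in\mathbb R$ if it has the form
$$q\operatorname{Re}w^2+a\operatorname{Re}w+c+O(|w|^{-2})$$
with real $a$ and $c$. The absent terms $\log|w|$ and $\operatorname{Re}w^{-1}$ would exert a force and a torque on a closed surface attached to the end.

**Proposition 4.1.** *There is a real analytic family of meromorphic functions $w=\varphi_d(z)$ on the closed unit disc, for $d$ near some $d_0$, with the following properties.*

1. *The function $\varphi_d$ is odd and real. It maps the boundary diffeomorphically onto the unit circle, and a collar to its exterior. Its poles are simple and lie at $0$ and at two real points $\pm z_1$. Its only critical points are two imaginary points $\pm z_0$, where it is locally three-to-one.*
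2. *For each $q\in\mathbb R$ there is exactly one harmonic function $u_d$ on the disc minus the poles that is invariant under $z\mapsto\pm\bar z$, vanishes on the boundary, and has ends of type $q$ at $\pm z_1$ and of type $0$ at $0$.*
3. *If $q\ne0$, then $d\mapsto\partial_zu_d(z_0)$ has a simple zero at $d_0$, and $\partial_z^2u_{d_0}(z_0)\neq0$.*

*Proof.* For $1<d\le1.02$ define $0<y_1<y_2$ by
$$\coth\frac{y_2+y_1}2=\frac{d+1}2,\qquad\coth\frac{y_2-y_1}2=\frac{(d+1)^2+1}4,$$
and put
$$\varphi=\frac1z\cdot\frac{z^2-e^{-y_2}}{1-e^{-y_2}z^2}\cdot\frac{1-e^{-y_1}z^2}{z^2-e^{-y_1}} .$$
Write $z=e^{-Y/2}$, and denote $Y$-derivatives by primes. Let
$$\tau=d+2\,\frac{\cosh Y-\cosh y_1}{\cosh y_2-\cosh y_1},\qquad C=\coth y_1=\frac{d^3+3d^2+4d-6}{2d^2}.$$
The formula for $C$ follows from the addition theorems. These also give $\tau'(y_1)=d^2/4$ and $\tau'(y_2)=(d+2)^2/4$, whence
$$\frac{\varphi'}{\varphi}=\frac{\tau^2}{2(\tau-d)(\tau-d-2)},\qquad \tau'^2=(\tau-d)^2+\frac{Cd^2}2(\tau-d)+\frac{d^4}{16}.$$
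In our range $1<C<1.09$. So the zero $Y_0$ of $\tau$ satisfies $\cosh Y_0=(C-4/d)/\sqrt{C^2-1}<-1$. As $\varphi$ has degree $-1$ on the boundary, this proves (1).

By the maximum principle, any function as in (2) equals $\operatorname{Re}U$, where $U=k_1U_1+k_2U_2$ with real $k_j$ and
$$U_1=\frac{\sinh Y}{\cosh Y-\cosh y_1},\qquad U_2=\frac{\partial U_1}{\partial y_1}.$$
Conversely, $\operatorname{Re}U$ satisfies (2) if and only if $k_2=q\,(\operatorname{Res}_{y_1}\varphi\,dY)^2$ and $\operatorname{Res}_{y_1}U\,d\varphi=0$.

To compute the last residue, put $\psi=(\varphi')^{-1/2}$. The quotient $P=\psi''/\psi$ is rational in $\tau$. Its only pole is at $\tau=0$, where $P\sim2(Y-Y_0)^{-2}$. At $\tau=\infty$ we have $\psi'/\psi=-\frac14+\frac{d+1}{2\tau}+O(\tau^{-2})$. Therefore
$$P=\frac1{16}-\frac{3(d+1)}{4\tau}+\frac{3d\,(8-4d^2-d^3)}{8\tau^2}.$$
With $\delta=Y-y_1$ we have the expansions
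$$\varphi'=\mathrm{const}\cdot\delta^{-2}\big(1-\tfrac13P(y_1)\delta^2-\tfrac16P'(y_1)\delta^3+\dots\big),$$
$$U_1=\delta^{-1}+\mathrm{const}+\tfrac1{12}(4-3C^2)\,\delta+\dots,\qquad U_2=\delta^{-2}+\mathrm{const}+\tfrac14(C^3-C)\,\delta+\dots$$
So the residue condition is $k_1A_1+k_2A_2=0$, where
$$A_1=\frac94-\frac3d+2d+\frac{d^2}2-C^2,\qquad A_2=C^3-C+\frac{7-d-4d^2-d^3}8 .$$
Differentiating $U_1=\tau'/(\tau-d)$ and $U_2=\frac{d^2}4\tau'/(\tau-d)^2$ gives $U_j'(Y_0)=\frac d4B_j$, where
$$B_1=C-\frac d4,\qquad B_2=1-\frac{3Cd}4+\frac{d^2}8 .$$

On $[1,1.02]$ the derivative of $C$ exceeds $4$. Hence $A_1$ and $B_2$ have negative derivative, and $A_2$ and $B_1$ have positive derivative. The endpoint values are as follows, with the second row rounded.

| $d$ | $A_1$ | $A_2$ | $B_1$ | $B_2$ |
|---|---|---|---|---|
| $1$ | $3/4$ | $1/8$ | $3/4$ | $3/8$ |
| $1.02$ | $0.687$ | $0.293$ | $0.832$ | $0.298$ |

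All four functions are therefore positive, and $A_1\ne0$ proves (2). The function $A_1B_2-A_2B_1$ has negative derivative. It equals $3/16$ at $d=1$ and is less than $-0.03$ at $d=1.02$. So it has a simple zero $d_0$ in between, and the same is true of
$$U'(Y_0)=\frac{d\,k_2}{4A_1}\,(A_1B_2-A_2B_1).$$

Finally, $(\tau-d)^3U'$ is a non-zero polynomial in $\tau$ of degree at most two. If $U''(Y_0)$ also vanished, $U'$ would be a multiple of $\tau^2(\tau-d)^{-3}$. It would then have a fixed sign on $|z|=1$, contradicting $\oint dU=0$. ∎

## 5. Blowing up cmc surfaces at a boundary circle

We normalise the torus of Section 3 to $H=\frac12$, write $\mathbb R^3=\mathbb C\times\mathbb R$, and magnify by $\varepsilon^{-1}$. The graph of $\varepsilon u(w)$, with its upward normal, has mean curvature $\varepsilon/2$ if and only if
$$\operatorname{div}\frac{\nabla u}{\sqrt{1+\varepsilon^2|\nabla u|^2}}=1 .\tag{5.1}$$
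For $\varepsilon=0$ this says that $u-|w|^2/4$ is harmonic. A function is called *even* if it is invariant under complex conjugation. We fix a Hölder exponent $\mu_0\in(0,1)$.

**Attaching a torus to an end.** For $s\in\mathbb R/\gamma_1\mathbb Z$, move the torus so that $f(s)=0$, $N(s)=e_3$, and the mirror plane is $\{\operatorname{Im}x=0\}$. Near this point the torus is the graph of
$$|x|^2/4+q(s)\operatorname{Re}x^2+O(|x|^3).$$
Here $q(s)\ne0$, since there are no umbilical points.

**Lemma 5.1.** *Fix $R>0$, and let $h$ range over a bounded set of even functions in $C^{2,\mu_0}(\{|w|=R\})$. For small $\varepsilon>0$ there are immersions $X$ of $T$ minus a disc, depending on $(s,h)$ in a $C^1$ manner, with the following properties.*

1. *A collar of $X$ is the graph of $\varepsilon u$ over $R\le|w|\le3R$, where $u$ solves (5.1) and $u=h$ on $|w|=R$.*
2. *Let $u_0$ be the function on $|w|\ge R$ with boundary values $h$ for which $u_0-|w|^2/4$ is harmonic with an end of type $q(s)$. As $\varepsilon\to0$, we have $u\to u_0$ in $C^3(\{|w|=2R\})$, uniformly and together with the first derivatives in $(s,h)$.*
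3. *Suppose that $h=h(s)$ has derivative bounded independently of $\varepsilon$. For small $\varepsilon$, the integral $\int(2H_X-\varepsilon)\langle\partial_sX,N\rangle\,dA$ vanishes only if $H_X\equiv\varepsilon/2$.*

*Statements (1) and (2) also hold for the round sphere in place of $T$, with $q=0$, for data invariant under $w\mapsto\pm\bar w$. In that case $H_X\equiv\varepsilon/2$, and $X$ has both symmetries.*

*Proof.* Move and reparameterise $f$ to obtain a smooth family of mirror-symmetric immersions $f_y$, where $y=(s,a,c)$ with $a,c$ small. We arrange that on a fixed coordinate disc
$$f_y(x)=(x,g_y(x)),\qquad g_y=c+a\operatorname{Re}x+O(|x|^2).$$

At $a=c=0$, let $j_1,j_2,j_3$ be the normal components of $\partial_cf_y$, $\partial_af_y$ and $\partial_sf_y$. Up to $O(|x|^2)$ they equal $1$, $\operatorname{Re}x$ and $0$. They come from a basis of the Killing fields that commute with the reflection. They are linearly independent because there is no cmc torus of revolution. By Proposition 3.3 they span the even Jacobi fields.

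Choose even functions $\sigma_k$, supported off the coordinate disc and smooth in $s$, with $\int\sigma_kj_l\,dA=\delta_{kl}$. Choose symmetric transversal fields $V_y$, equal to $e_3$ on the disc and to $N$ on the supports of the $\sigma_k$.

Let $\rho>0$ be smooth on $T\setminus\{0\}$ and equal to $|x|$ near $0$. On $T\setminus\{|x|<\varepsilon R\}$ we use the scale-invariant Hölder norms on balls of radius $\rho/2$, weighted by $(\rho/\varepsilon)^{3/2}$. With $y=(s,\varepsilon a,\varepsilon^2c)$ we set $X=\varepsilon^{-1}(f_y+\varepsilon^2vV_y)$. We solve the following system for $(v,a,c,\kappa)$, with $v$ even:
$$\varepsilon^{-2}\rho^2\,(2H_{\varepsilon X}-1)=\kappa\,\varepsilon^{3/2}\rho^2\sigma_3,$$
$$\varepsilon^{-2}g_y(\varepsilon w)+v(\varepsilon w)=h(w)\ \text{ on }|w|=R,\qquad \varepsilon^{-3/2}\!\int v\sigma_k\,dA=0\quad(k=1,2,3).$$

Put $Lv=J(\langle V,N\rangle v)$, evaluated at $a=c=0$. The linear part of the system is
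$$\mathcal A(v,a,c,\kappa)=\Big(\rho^2(Lv-\kappa\varepsilon^{3/2}\sigma_3),\ \ v+a\operatorname{Re}w+c,\ \ \varepsilon^{-3/2}\!\int v\sigma_k\,dA\Big).$$
Its only inhomogeneous term is the boundary value $h-|w|^2/4-q(s)\operatorname{Re}w^2$. The remainder and its first derivatives are $O(\varepsilon)$ on bounded sets. Indeed, on the disc its nonlinear part is of size $\varepsilon^2\rho^2(|\nabla v||\nabla^2v|+|\nabla v|^2)$, which is $O(\varepsilon(\varepsilon/\rho)^{3/2})$.

The operator $\mathcal A$ has index zero. We claim that it is invertible, uniformly in $s$ and in small $\varepsilon$. Otherwise there is a sequence with $\varepsilon\to0$ and $\|v\|+|a|+|c|+|\kappa|=1$ whose images tend to zero. We pass to limits on three scales.

- *On $T\setminus\{0\}$*, the functions $\varepsilon^{-3/2}v$ converge to some $v_\infty=O(\rho^{-3/2})$. By this bound and evenness, $Lv_\infty-\kappa\sigma_3$ is a combination of the Dirac mass at $0$ and its derivative along the mirror. Pairing with $j_1$ and $j_2$ shows that both coefficients vanish. Pairing with $j_3$ gives $\kappa=0$. The orthogonality conditions then give $v_\infty=0$.
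- *On $|w|\ge R$*, the limit is harmonic and $O(|w|^{-3/2})$, so it has no Fourier modes of order $0$ or $1$. Its boundary values are $-a\operatorname{Re}w-c$. Hence $a=c=0$, and the limit vanishes.
- *On an intermediate scale*, the rescaled limit is harmonic on $\mathbb C^\times$ and bounded by a multiple of $|w|^{-3/2}$. So it vanishes too.

Thus the weighted supremum of $v$ tends to zero. Schauder's estimates now contradict the normalisation, which proves the claim.

The contraction principle gives a solution that is bounded, together with its first derivatives in $(s,h)$, uniformly in $\varepsilon$. On the scale of $w$, the functions $v$ and these derivatives subconverge to harmonic functions that are $O(|w|^{-3/2})$. The boundary condition determines these limits, as well as the limits of $a$, $c$ and their derivatives. With interior regularity this proves (1) and (2).

For (3), note that $2H_X-\varepsilon=\kappa\varepsilon^{9/2}\sigma_3$, and that $\varepsilon\langle\partial_sX,N\rangle\to j_3$ on the support of $\sigma_3$. Since $\int\sigma_3j_3\,dA=1$, the integral in (3) is a non-zero multiple of $\kappa$.

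On the sphere, the Jacobi fields with both symmetries are the multiples of $j_1$. The same proof applies with the unknowns $(v,c)$ only. ∎

**Opening a branch point.** We use the spinor representation of surfaces [16].

**Lemma 5.2.** *Fix $r>0$ and a compact set of even functions in $C^5(\{|Z|=r\})$. For $h$ near this set and small $|\varepsilon|$, there are a map $X=(W,\varepsilon u)$ on $\{|z|\le r\}$ and a real number $\mu$, both $C^1$ in $(\varepsilon,h)$, with the following properties.*

1. *For $\varepsilon=0$ we have $W=z^3$ and $u_z(0)=0$. The function $u+\mu\operatorname{Re}z$ has boundary values $h$ and differs from $|W|^2/4$ by a harmonic function.*
2. *Over $r/2\le|Z|\le r$ in the threefold cover $W=Z^3$, the map $X$ is the graph of $\varepsilon u$, where $u$ solves (5.1). On $|Z|=r$ we have $u+\mu\operatorname{Re}Z=h$.*
3. *If $u_{zz}(0)\ne0$ at $\varepsilon=0$, then for nearby data with $\varepsilon>0$ the map $X$ is an immersion with mean curvature $\varepsilon/2$.*

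*Proof.* Consider $C^{1,\mu_0}$ functions with $\psi_k(\bar z)=\overline{\psi_k(z)}$ that solve
$$\partial_{\bar z}\psi_1=-\tfrac14\varepsilon^2\varrho\,\bar\psi_2,\qquad\partial_{\bar z}\psi_2=\tfrac14\varrho\,\bar\psi_1,\qquad\varrho=|\psi_1|^2+\varepsilon^2|\psi_2|^2 .$$
Then the forms
$$dW=\psi_1^2\,dz-\varepsilon^2\bar\psi_2^2\,d\bar z,\qquad du=2\operatorname{Re}(\psi_1\psi_2\,dz)$$
are closed. The resulting map $X$ is conformal with metric $\varrho^2|dz|^2$, and $\Delta X=\varepsilon\varrho^2N$.

Write $\psi_k$ as a holomorphic function $\phi_k$ plus the Cauchy transform of the right-hand side. For $\varepsilon=0$ this system is triangular. By the implicit function theorem, its solutions are parameterised smoothly by $(\varepsilon,\phi_1,\phi_2)$.

Normalise $\phi_1(0)=0$ and $W(0)=0$. Near the boundary let $Z=W^{1/3}$ be the branch close to $z$. On $|z|=r$ we impose
$$|Z|=r,\qquad u+\mu\operatorname{Re}Z=h(rZ/|Z|).$$
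For $\varepsilon=0$ these conditions are solved by $\phi_1=\sqrt3\,z$, with $u$ and $\mu$ as in (1).

The linearisation there is again triangular. The variations of $W$ are the functions $z^3k(z)$ with $k$ holomorphic and real on the real axis, and the first condition prescribes $\operatorname{Re}k$ on the boundary. The variations of $(\phi_2,u(0))$ give all even harmonic functions without linear term, and $\mu$ supplies that term. So the linearisation is invertible, and the implicit function theorem gives (1) and (2).

Finally, $\psi_1$ does not vanish away from $0$. At $\varepsilon=0$ we have $u_{zz}(0)=\sqrt3\,\psi_2(0)$. Hence $\varrho>0$ in the situation of (3). ∎

**The main result.** We can now assemble the surfaces.

**Theorem 5.3.** *Let $g\in\{1,2\}$. For every sufficiently small $\varepsilon>0$, the unit circle is spanned by a surface of genus $g$ with constant mean curvature $\varepsilon/2$. Along subsequences as $\varepsilon\to0$, these surfaces behave as follows.*

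1. ***The limit at the circle is flat.*** *It is the exterior of the unit disc for $g=1$, and the branched plane $\varphi_{d_0}$ for $g=2$.*
2. ***The blow-down is closed.*** *After scaling by $\varepsilon$, the limit is a Wente torus for $g=1$. For $g=2$ it consists of two congruent Wente tori and a sphere.*
3. ***The branch points blow up to minimal surfaces.*** *For $g=2$, magnification by $\varepsilon^{-3}$ at either branch point yields Enneper's surface.*

*Consequently, by Proposition 2.1 and [8], a circle is spanned by a non-umbilical cmc surface of genus $g\ge 0$ if and only if $g\geq1$.*

**Remark 5.4.** The torus can slide along its mirror curve, and this is the only obstruction left open by Lemma 5.1. In genus two the branch points also have to be placed correctly. Proposition 4.1(3) achieves this for all positions $s$ at once, because $d_0$ does not depend on $q$.

*Proof of Theorem 5.3.* We first construct a closed $C^1$ loop $s\mapsto X_s$ of immersed surfaces of genus $g$ with a common boundary circle. They will have mean curvature $\varepsilon/2$ except on the tori supplied by Lemma 5.1.

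For $g=1$ we apply that lemma with $R=1$ and $h=\frac14$.

For $g=2$ let $\varphi=\varphi_{d_0}$ and $b_0=\varphi(z_0)\in i\mathbb R$. Fix $R$ large and $r$ small. Let $\Omega$ be the closed unit disc with five open discs removed. Three of them are the components of $\{|\varphi|>2R\}$. The other two are the components of $\{|\varphi\mp b_0|<r^3/2\}$ that contain $\pm z_0$. We give $\Omega$ the flat metric $|d\varphi|^2$. All functions will be invariant under $z\mapsto\pm\bar z$.

Let $h$ be $C^{2,\mu_0}$ data on the five new boundary circles. By the implicit function theorem, for small $\varepsilon$ Equation (5.1) has a solution $u$ on $\Omega$ with these boundary values and with $u=\frac14$ on $|z|=1$. By interior regularity, $u$ depends smoothly on $(\varepsilon,h)$ in every $C^k$ norm on interior compact sets. Given $s$, and given $b\in i\mathbb R$ near $b_0$, we produce new boundary data $\mathcal G(\varepsilon,s,b,h)$ as follows.

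- At $z_1$, feed the values of $u$ on $|w|=R$ into Lemma 5.1 for the torus, and evaluate the result on $|w|=2R$.
- At $0$, do the same with the sphere.
- At $z_0$, feed the values of $u$ on the threefold circle $|w-b|=r^3$ into Lemma 5.2, in the coordinate $W=(w-b)/i$. Evaluate the resulting function $u+\mu\operatorname{Re}Z$ on $\partial\Omega$.

At $-z_1$ and $-z_0$ we use the copies rotated by $\pi$ about the vertical axis. We have to solve
$$h=\mathcal G(\varepsilon,s,b,h),\qquad\mu(\varepsilon,b,h)=0.\tag{5.2}$$
These maps are $C^1$ in $(s,b,h)$, and together with their derivatives they extend continuously to $\varepsilon=0$. The derivative $\partial_h\mathcal G$ is compact, since it takes values in $C^3$.

Let $\varepsilon=0$ and $b=\varphi_d(z_0)$, with $d$ near $d_0$. By the maximum principle on the overlapping annuli, $h$ is a fixed point of $\mathcal G$ exactly when it is the boundary value of $|w|^2/4+u_d$. Here $u_d$ is the function of Proposition 4.1 with $q=q(s)$. The uniqueness in that proposition shows that $1-\partial_h\mathcal G$ is injective, hence invertible.

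At the fixed point, $\mu$ is a non-vanishing smooth multiple of $\partial_zu_d(z_0)$. So it has a simple zero at $d_0$. By the chain rule, its derivative with respect to $b$ along the fixed points is non-zero. The linearisation of (5.2) in $(h,b)$ is therefore invertible.

Thus for small $\varepsilon$ the system (5.2) has a unique nearby solution $(h,b)$ for every $s\in\mathbb R/\gamma_1\mathbb Z$. Its $s$-derivative is bounded uniformly in $\varepsilon$.

On each overlapping annulus we now have two solutions of (5.1) with the same boundary values, and they agree by the maximum principle. So the pieces fit together. By Proposition 4.1(3) and Lemma 5.2(3), the result $X_s$ is an immersion. It is obtained from a disc by replacing two subdiscs with punctured tori, so it has genus two. Its boundary is the unit circle at height $\varepsilon/4$.

In both cases, consider the function
$$E(s)=\operatorname{Area}(X_s)+\frac\varepsilon3\int\langle X_s,N\rangle\,dA$$
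on the circle $\mathbb R/\gamma_1\mathbb Z$. Since the boundary is fixed,
$$E'(s)=-\int(2H_{X_s}-\varepsilon)\langle\partial_sX_s,N\rangle\,dA .$$
Only the $g$ tori contribute to this integral, and for $g=2$ their contributions are equal. At a maximum of $E$, Lemma 5.1(3) gives $H_{X_s}\equiv\varepsilon/2$. The surface is smooth up to its boundary by elliptic regularity.

Statements (1) and (2) follow from the construction. For (3), the spinors of Lemma 5.2 satisfy $\psi_1(0)=O(\varepsilon^2)$. Hence $\varepsilon^{-1}\psi_1(\varepsilon z)\to\sqrt3\,z$, while $\psi_2(\varepsilon z)$ tends to a real constant $k\ne0$. It follows that
$$\varepsilon^{-3}\big(X(\varepsilon z)-X(0)\big)\longrightarrow\big(z^3-k^2\bar z,\ \sqrt3\,k\operatorname{Re}z^2\big),$$
which is Enneper's surface. ∎
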